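\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\ol}{\overline}
\newcommand{\bdy}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\PP}{\mathbf P}
\newcommand{\MM}{\mathbf M}
\newcommand{\KK}{\mathbf K}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\Zt}{\mathbb Z/2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}

\title{Conformal invariance of $\CLE_\kappa$ on compact Riemann surfaces\\ for $\kappa\in(8/3,8)$}
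\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nested conformal loop ensemble $\CLE_\kappa$ is known to be conformally invariant on the Riemann sphere, by work of Kemppainen and Werner for $\kappa\in(8/3,4]$ and of Gwynne, Miller and Qian for $\kappa\in(4,8)$. We extend this to every compact Riemann surface $\Sigma$, of any genus and with or without boundary, for all $\kappa\in(8/3,8)$. For each class in $H_1(\Sigma;\Zt)$ we show that there is exactly one law on loop configurations of that class which has the local Gibbs property of $\CLE_\kappa$. The main step is a crossing estimate for multichordal $\CLE_\kappa$ which is uniform in the number of marked points and in the way that they are wired.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec-intro}

Schramm's $\SLE_\kappa$~\cite{Sch} is a random curve in a simply connected planar domain. It is expected, and in several cases known, to be the scaling limit of one interface of a critical lattice model. The family of all interfaces is described by the conformal loop ensemble $\CLE_\kappa$, $\kappa\in(8/3,8)$, which was defined by Sheffield~\cite{She} and whose basic properties were established in~\cite{SW,IG}. Its loops are simple and disjoint when $\kappa\le4$. When $\kappa>4$ they touch themselves, each other and the boundary. The lattice model to keep in mind is the loop $O(n)$ model, which gives each loop the weight
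\[
n=-2\cos(4\pi/\kappa)\in(0,2].
\]

This lattice model makes sense on any surface, and its scaling limit should depend only on the conformal structure. The constructions of $\CLE_\kappa$, however, start from the boundary of a simply connected domain, and each further topology has needed its own argument. Whole-plane $\CLE_\kappa$ is a limit of ensembles in large domains~\cite{MWW}. It was shown to be M\"obius invariant by Kemppainen and Werner~\cite{KW} for $\kappa\le4$ and by Gwynne, Miller and Qian~\cite{GMQ} for $\kappa>4$. Ensembles on an annulus appear in~\cite{SWW,ARS} for $\kappa\le4$. For $\kappa>4$, the paper~\cite{GMQ} characterizes $\CLE_\kappa$ on an annulus with a prescribed number of non-contractible loops. These works either use the Brownian loop soup, which requires $\kappa\le4$, or condition a planar ensemble on some of its loops, which only produces surfaces of genus zero. Apart from special values of $\kappa$ where a lattice model or a free field is available, we know of no construction in positive genus.

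In this paper we treat all compact surfaces and all $\kappa\in(8/3,8)$. The ensemble is specified by a local rule. Take two nested topological disks $U\subset V$ in the surface, and follow the loops from outside $V$ until they reach $U$. What is left is a simply connected domain with an even number of loose ends on its boundary, joined in pairs by the strands that have been explored. For $\CLE_\kappa$ in a disk, Ambrosio, Miller and Yuan~\cite{AMY} showed that the unexplored part is a \emph{multichordal $\CLE_\kappa$}. We call a law on loop configurations on a surface \emph{Gibbs} if the same is true for all $U$ and $V$ (Definition~\ref{def-gibbs}). Resampling inside a disk can change the number and the homotopy types of the non-contractible loops. It cannot change the sum of the homology classes of the loops modulo two, which we call the \emph{class} of the configuration. Our main result says that the class is the only choice to be made.

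\begin{thm}\label{thm-main}
Let $\kappa\in(8/3,8)$ and let $\Sigma$ be a connected compact Riemann surface, with or without boundary. For each $\sigma\in H_1(\Sigma;\Zt)$ there is exactly one Gibbs probability measure $\PP_\Sigma^\sigma$ on loop configurations of class $\sigma$. Every Gibbs probability measure on $\Sigma$ is a convex combination of these. A conformal or anticonformal homeomorphism $f:\Sigma\to\Sigma'$ maps $\PP_\Sigma^\sigma$ to $\PP_{\Sigma'}^{f_*\sigma}$.
\end{thm}

In particular $\PP_\Sigma^0$, which we call \emph{$\CLE_\kappa$ on $\Sigma$}, is invariant under all conformal automorphisms of $\Sigma$. A closed surface of genus $g$ carries exactly $4^g$ extremal Gibbs measures. The new measures agree with the known ones.

\begin{thm}\label{thm-identify}
Let $\kappa\in(8/3,8)$. The Gibbs measure on the disk is nested $\CLE_\kappa$, and the Gibbs measure on the sphere is whole-plane $\CLE_\kappa$. Let $\gamma$ be the $(M+1)$st outermost loop winding around $0$ in a $\CLE_\kappa$ on the unit disk. If $\gamma$ misses the unit circle, let $A$ be the annulus between them. Given $\gamma$, the loops in $A$ have the law $\PP_A^{M\bmod 2}$ conditioned to have exactly $M$ non-contractible loops.
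\end{thm}

Thus Theorems~1.1 and~1.2 of~\cite{GMQ} are the cases of the sphere and the annulus. We do not claim an independent proof of them, since some results that we quote build on~\cite{GMQ}. We do not consider non-compact surfaces, and we do not compute partition functions.

\subsection*{Overview of proof strategy: forgetting boundary conditions}

The heart of the proof is a statement about simply connected domains (Theorem~\ref{thm-mixing}). Suppose that a region is separated from the marked points of a multichordal $\CLE_\kappa$ by one or two conformal rectangles. Then, up to a bounded density, the law of the configuration in the region depends on the boundary conditions only through a parity. The bound is uniform in the number of marked points and in their wiring. For the critical random-cluster model with $1\le q\le4$, estimates that are uniform in boundary conditions come from positive association~\cite{DST}. That tool is not available in our range of $\kappa$. We use the partition functions of multiple $\SLE_\kappa$ instead. They show that among $N$ chords, a fixed fraction turns back within depth $O(1/N)$, and iterating this removes all the chords that parity allows. The idea that many crossings force thin channels goes back to Aizenman~\cite{Aiz}. This part occupies Section~\ref{sec-mixing}.

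In Section~\ref{sec-bordered} we cut a surface with boundary into disks along thin bands, using so many bands that any two of them can be spared. The law of the strands in one or two bands given the others is then a question about a disk. These conditional laws have bounded densities, so they can be assembled into a joint law by the argument behind the Hammersley--Clifford theorem~\cite{Bes}. Hatcher's surgery of arcs~\cite{Hat} shows that the result does not depend on the bands. As in~\cite{GMQ}, uniqueness comes from a resampling Markov chain.

In Section~\ref{sec-closed} we treat closed surfaces. Removing the inside of a small loop creates a boundary, so only the law of this loop has to be found. We determine it by comparing loops in three different places. Appendix~\ref{sec-appendix} collects the standard facts about SLE and CLE that we use.

\section{Preliminaries}
\label{sec-prelim}

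We fix notation in Section~\ref{sec-notation}, describe multichordal $\CLE_\kappa$ in terms of partition functions in Section~\ref{sec-multi}, and define the Gibbs property in Section~\ref{sec-gibbs}.

\subsection{Basic notation}
\label{sec-notation}

We fix $\kappa\in(8/3,8)$ and put $h=(6-\kappa)/(2\kappa)$. All constants may depend on $\kappa$. We write $a\asymp b$ if $C^{-1}b\le a\le Cb$, for numbers or for measures. Boundary points of simply connected domains are prime ends, and we write $B(x,r)$ for the half-disk $\{z\in\HH:|z-x|<r\}$.

A \emph{rectangle of length $\ell$} is a conformal image of $(0,\ell)\times(0,1)$. Its horizontal sides will always lie on the boundary of the ambient domain. A \emph{crossing} is a minimal arc of a curve which joins the two vertical sides inside the closed rectangle.

All CLEs are nested, and loops are unrooted and unoriented. A \emph{loop configuration} on a compact surface $\Sigma$ is a countable family $\Gamma$ of loops, finitely many of which have diameter greater than any given $\ep>0$. Small loops are contractible, so the class $\sum_{\gamma\in\Gamma}[\gamma]\in H_1(\Sigma;\Zt)$ is a finite sum. We write $\Sigma^\circ=\Sigma\setminus\bdy\Sigma$. For a closed set $X$, we let $\Gamma|_X$ be the family of maximal arcs in $X$ of the curves of $\Gamma$, whole loops included.

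\subsection{Multichordal CLE}
\label{sec-multi}

A \emph{polygon} $(D,x)$ is a simply connected domain, conformally equivalent to $\HH$, with $2N\ge0$ distinct marked boundary points. Map it to $\HH$ so that the marked points are finite. For a subdomain $D'$ and a conformal map $\phi:D'\to\HH$, let $H_{D'}(a,b)=\phi'(a)\phi'(b)/(\phi(a)-\phi(b))^2$. If $\alpha=\{\{a_1,b_1\},\dots,\{a_N,b_N\}\}$ is a planar pairing of the marked points, set
\begin{equation}\label{eqn-cascade}
\QQ_\alpha(d\eta_1,\dots,d\eta_N)=\prod_{k=1}^N H_{D_k}(a_k,b_k)^h\,\PP^{\SLE}_{D_k;a_k,b_k}(d\eta_k).
\end{equation}
Here $D_k$ is the component of $\HH\setminus(\eta_1\cup\dots\cup\eta_{k-1})$ with $a_k$ and $b_k$ on its boundary, and the factor is zero if there is no such component. The measure $\QQ_\alpha$ does not depend on the order of the links. Its total mass is the pure partition function $\cZ_\alpha(x)\in(0,\infty)$, which is conformally covariant with weight $h$ at each point. See~\cite{KL,PW} for $\kappa\le4$ and~\cite{Wu,Zhan,AHSY,FLPW} for $\kappa>4$.

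Let $\MM_{D,x}$ be the probability measure obtained by normalizing $\sum_\alpha\QQ_\alpha$, adding independent $\CLE_\kappa$'s in the complementary components of the chords, and mapping back to $D$. Let $\beta$ be any pairing of the marked points, planar or not, and let $\cL(\alpha,\beta)$ be the number of cycles formed by $\alpha$ and $\beta$. We define the probability measure
\begin{equation}\label{eqn-mcle}
\PP^\beta_{D,x}\ \propto\ n^{\cL(\alpha,\beta)}\,\MM_{D,x}.
\end{equation}
For $N=0$ this is $\CLE_\kappa$, and we write $\PP_D$. Since $0\le\cL\le N$,
\begin{equation}\label{eqn-change-beta}
\PP^\beta_{D,x}\le C^N\MM_{D,x}\quad\text{and}\quad\PP^\beta_{D,x}\le C^N\PP^{\beta'}_{D,x}\qquad\text{for all }\beta,\beta'.
\end{equation}

The next lemma gives the formula for link probabilities that is conjectured in~\cite{AMY} and~\cite[Remark~1.3]{FLPW}. It follows quickly from the results of those papers.

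\begin{lem}\label{lem-identify}
If $\beta$ is planar, then $\PP^\beta_{D,x}$ is the multichordal $\CLE_\kappa$ of~\cite{AMY}.
\end{lem}
\begin{proof}
For $N\le1$ this is the definition. For $N=2$ it is the formula of Miller and Werner~\cite{MWe}, as noted in~\cite[Remark~1.3]{FLPW}. For $N>2$, by~\cite[Theorem~1.6]{AMY} the law of the chords is characterized by the following property. Fix four marked points. Condition on the event that they are paired among themselves, and on the other $N-2$ chords. If the four points lie on the boundary of one complementary component $D'$, then the two remaining chords have the law for $N=2$ in $D'$, with the induced exterior pairing.

To check this for~\eqref{eqn-mcle}, put the two links among the four points last in~\eqref{eqn-cascade}. The first $N-2$ factors are the same for both planar pairings $\alpha'$ of the four points, and the last two give $\QQ_{\alpha'}$ in $D'$. If $\beta'$ is the induced pairing, then $\cL(\alpha,\beta)-\cL(\alpha',\beta')$ does not depend on $\alpha'$. So the conditional law is~\eqref{eqn-mcle} in $D'$.
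\end{proof}

\begin{lem}[Markov properties]\label{lem-markov}
Let $\Gamma$ have law $\PP^\beta_{D,x}$, and perform one of the following explorations.
\begin{enumerate}[(a)]
\item Reveal the chords from a given set of marked points, and let $D'$ be a complementary component.
\item Follow the chord from one marked point up to a stopping time, and let $D'$ be the component in which it continues.
\item Let $U\subset V\subset D$ be simply connected, with $U$ at positive distance from $D\setminus V$ when $D$ is mapped to the unit disk. Reveal the maximal arcs of the curves of $\Gamma$ which meet $D\setminus V$ and avoid $U$, and let $D'$ be the complementary component containing $U$.
\end{enumerate}
Given everything outside $D'$, the configuration in $D'$ has law $\PP^{\beta'}_{D',x'}$. Here $x'$ consists of the loose ends and unused marked points on $\bdy D'$, and $\beta'$ is the induced pairing.
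\end{lem}
\begin{proof}
Part (a) follows from~\eqref{eqn-cascade} as in the last proof. For planar $\beta$, part (b) is~\cite[Theorem~1.6(iii)]{AMY} and part (c) is the partial exploration theorem of~\cite[Section~1.2.2]{AMY}. In (c) we may also condition on the other complementary components. Indeed, they carry independent $\CLE_\kappa$'s given the chords and the loops which meet $D\setminus V$, by~\cite{SW} and~\cite[Lemma~3.2]{GMQ}. A general $\beta$ is obtained from a planar $\beta_0$ by the weight $n^{\cL(\alpha,\beta)-\cL(\alpha,\beta_0)}$. Given the exploration, this is a constant times $n^{\cL(\alpha',\beta')-\cL(\alpha',\beta_0')}$, where $\alpha'$ is the pairing formed in $D'$.
\end{proof}

\subsection{The Gibbs property}
\label{sec-gibbs}

A \emph{window} in $\Sigma$ is a pair $U\subset V\subsetneq\Sigma^\circ$ of interiors of closed topological disks in $\Sigma$, with $U$ at positive distance from $\Sigma^\circ\setminus V$. The disks may meet $\bdy\Sigma$. Given a loop configuration, reveal the maximal arcs of its loops which meet $\Sigma^\circ\setminus V$ and avoid $U$. Remove the closure of their union from $V$, and let $D$ be the component containing $U$. Let $x$ be the set of ends of the revealed arcs which are not whole loops, and let $\beta$ be the pairing of $x$ by these arcs. The \emph{exterior} of the window consists of the revealed arcs and the loops in the components other than $D$. The rest is the \emph{content} of $D$.

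\begin{defn}\label{def-gibbs}
A measure on loop configurations is \emph{Gibbs for the window} $(U,V)$ if $(D,x)$ is almost everywhere a polygon and the conditional law of its content given the exterior is $\PP^\beta_{D,x}$. It is \emph{Gibbs} if it is Gibbs for every window.
\end{defn}

This definition is invariant under conformal and anticonformal maps. Two configurations with the same exterior differ by cycles in the disk $\ol V$, so they have the same class. Conditioning a Gibbs measure on the class therefore gives a Gibbs measure. Hence only the existence and uniqueness of $\PP_\Sigma^\sigma$ need to be proved in Theorem~\ref{thm-main}.

\begin{lem}\label{lem-doeblin}
Let $\rho_1,\dots,\rho_m$ be probability measures. On the product of their spaces, prescribe for each $i$ a conditional law of the $i$th coordinate given the others, which is always at least $c\rho_i$ for some $c>0$. Then at most one probability measure has these conditional laws.
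\end{lem}
\begin{proof}
Such a measure is invariant under resampling the coordinates in turn. This kernel is at least $c^m\bigotimes_i\rho_i$, so it is a strict contraction in total variation.
\end{proof}

We often use the lemma as follows. Suppose that some data $\omega$ determine finitely many disjoint polygons and a pairing of all their marked points. Let
\begin{equation}\label{eqn-joint}
\PP_\omega\ \propto\ n^{\cL}\,\bigotimes_i\MM_{D_i,x_i},
\end{equation}
where $\cL$ counts the cycles formed by the pairing and the chords. If the content of each polygon has the law~\eqref{eqn-mcle} given $\omega$ and the other contents, then the joint law of the contents given $\omega$ is $\PP_\omega$. The same holds if each content is conditioned on an event of positive probability.

\section{Multichordal CLE forgets its boundary conditions}
\label{sec-mixing}

This section proves the two estimates on which the construction rests. We prove a large deviation bound in Section~\ref{sec-pairs}, deduce the crossing estimate in Section~\ref{sec-rsw}, and deduce the mixing estimate in Section~\ref{sec-ratio}.

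\begin{defn}\label{def-frame}
A \emph{frame} is a simply connected domain $S$ with one or two disjoint rectangles in it, called its \emph{ends}. One vertical side of each end, the \emph{inner} side, is a crosscut of $S$. The other three sides lie on $\bdy S$, and the second vertical side is the \emph{outer} side. The rest $Z$ of $S$ is the \emph{zone}. A polygon $(D,x)$ \emph{extends} the frame if $D$ is obtained from $S$ by attaching pieces along the outer sides, and each marked point lies on or beyond an outer side. The extension is \emph{odd} if there are two ends with an odd number of marked points at each, and \emph{even} otherwise.
\end{defn}

\begin{prop}\label{prop-rsw}
There are $L_0<\infty$ and, for each $\ell>0$, a number $q(\ell)>0$ such that the following holds under every $\PP^\beta_{D,x}$.
\begin{enumerate}[(i)]
\item Suppose that $(D,x)$ extends a frame whose ends have length at least $\ell$. With probability at least $q(\ell)$, the number of chords which meet $\ol Z$ is zero in the even case and one in the odd case.
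\item Suppose that a disk $Z$ is surrounded in $D$ by a conformal image of $(0,L_0)\times(\mathbb R/\mathbb Z)$. With probability at least $1/2$, no chord meets $\ol Z$.
\end{enumerate}
\end{prop}

\begin{thm}\label{thm-mixing}
Let two polygons extend the same frame, whose ends have length at least $\ell$, and suppose that both extensions are even or both are odd. For any exterior pairings, the two laws of $\Gamma|_{\ol Z}$ are equivalent, with density between $1/C$ and $C$. The constant $C$ depends only on $\kappa$ and $\ell$.
\end{thm}

\subsection{Isolated pairs of marked points}
\label{sec-pairs}

Let $y,y'$ be consecutive marked points. We say that a crosscut $\chi$ \emph{isolates} them \emph{at distance $L$} if it cuts off a subdomain, the \emph{channel}, with the following two properties. Its boundary contains the arc $[y,y']$ and no other marked point, except possibly at the ends of $\chi$. The extremal distance in it between $[y,y']$ and $\chi$ is at least $L$. The pair \emph{escapes} if the chord from $y$ meets $\ol\chi$.

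\begin{lem}\label{lem-pairs}
There are a constant $C$ and a function $\ep(L)$, tending to $0$ as $L\to\infty$, with the following property. If a polygon with $2N$ marked points has $k$ pairs isolated at distance $L$, with disjoint channels, then for every $\beta$,
\[
\PP^\beta_{D,x}[\text{all $k$ pairs escape}]\le C^N\ep(L)^k .
\]
\end{lem}

We may assume that $L$ is large. For a given pair, map $D$ to $\HH$ so that $[y,y']$ goes to $[-1,1]$ and an end of $\chi$ goes to $\infty$. Since $\chi$ is connected and unbounded,
\begin{equation}\label{eqn-channel}
\text{the channel contains $B(0,R)$, where $R=R(L)\to\infty$ as $L\to\infty$.}
\end{equation}
Replacing $\chi$ by the semicircle of radius $R/2$ only enlarges the event of escape. So we may also assume that the ends of the crosscuts are not marked.

\begin{proof}[Proof of Lemma~\ref{lem-pairs} for $\kappa\in(4,8)$]
Label the marked points cyclically so that at least $k/2$ of the pairs belong to $\beta_0=\{\{1,2\},\{3,4\},\dots\}$. We will show that under $\PP^{\beta_0}$ one such pair escapes with probability $o(1)$ as $L\to\infty$, uniformly in the polygon. This is enough. Indeed, follow the chord from $y$ until it hits $\chi$. If it does, then by Lemma~\ref{lem-markov}(b) we are left with a polygon with the same pairing $\beta_0$, in which the other channels are unchanged. So the bounds multiply, and~\eqref{eqn-change-beta} gives the lemma.

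For $x_1<\dots<x_{2N}$, let $\cF_N(x)=\sum_\alpha n^{\cL(\alpha,\beta_0)}\cZ_\alpha(x)$. Feng, Liu, Peltola and Wu~\cite{FLPW} identify this sum with a Coulomb gas integral. For $\kappa\in(4,8)$ and the pairing $\beta_0$, their formula reads
\begin{equation}\label{eqn-coulomb}
\cF_N(x)=c_\kappa^N\int_{x_1}^{x_2}\!\!\cdots\!\int_{x_{2N-1}}^{x_{2N}}\ \prod_{a<b}|z_a-z_b|^{2q_aq_b/\kappa}\,du_N\cdots du_1 .
\end{equation}
Here $z=(x_1,u_1,x_2,x_3,u_2,x_4,\dots)$, each $x_i$ has charge $q=1$, each $u_r$ has charge $q=-2$, and $c_\kappa$ is such that $\cF_1(x_1,x_2)=n(x_2-x_1)^{-2h}$. The integrand is positive. The partial sums of the charges lie in $\{-1,0,1\}$ and their total is zero. So if all the $z_a$ lie in $[-1,1]$, summation by parts gives, for smooth $f$ and $G$,
\begin{equation}\label{eqn-parts}
\Big|\sum_aq_af(z_a)\Big|\le\int_{-1}^1|f'|,\qquad
\Big|\sum_{a,b}q_aq_bG(z_a,z_b)\Big|\le\int_{-1}^1\!\int_{-1}^1|\bdy_s\bdy_tG| .
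\end{equation}
These bounds do not depend on the number of points.

By~\eqref{eqn-channel} and a M\"obius map, we can assume that $y,y'\in(2-\ep,2+\ep)$ with $\ep=O(1/R)$, that $B(2,2\sqrt\ep)$ lies in the channel, and that the other marked points $x$ lie in $[-1,1]$. Let $v\in(y,y')$ be the last integration variable in~\eqref{eqn-coulomb}. The function $f(s)=\log|y-s|+\log|y'-s|-2\log|v-s|$ has $f'=O(\ep)$ on $[-1,1]$. By~\eqref{eqn-parts},
\begin{equation}\label{eqn-factor}
\cF_N(x,y,y')=e^{O(\ep)}\,n|y-y'|^{-2h}\,\cF_{N-1}(x).
\end{equation}

Next let $\xi$ be a curve from $y$ to $y'$ in the closure of $B(2,\sqrt\ep)$, and let $g$ be its hydrodynamically normalized mapping-out function. Then $g(z)-z=O(\ep)$ on a fixed complex neighborhood of $[-1,1]$. Substitute $g(u_r)$ for the integration variables in $\prod_ig'(x_i)^h\cF_{N-1}(g(x))$. The logarithm of the ratio of the resulting integrand to that of $\cF_{N-1}(x)$ is
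\[
\frac1\kappa\sum_{a,b}q_aq_b\log\frac{g(z_a)-g(z_b)}{z_a-z_b}+\frac{4-\kappa}{2\kappa}\sum_aq_a\log g'(z_a),
\]
where the quotient means $g'(z_a)$ if $a=b$. By~\eqref{eqn-parts} this is $O(\ep)$.

Now put the link $\{y,y'\}$ first in~\eqref{eqn-cascade}. The $\PP^{\beta_0}$-probability that the chord from $y$ ends at $y'$ and stays in the closure of $B(2,\sqrt\ep)$ equals
\[
\frac{n|y-y'|^{-2h}}{\cF_N(x,y,y')}\ \mathbf E^{\SLE}_{\HH;y,y'}\Big[\mathbf 1_{\{\xi\subset \ol{B(2,\sqrt\ep)}\}}\prod_ig'(x_i)^h\,\cF_{N-1}(g(x))\Big].
\]
By the two estimates above, this is $e^{O(\ep)}\PP^{\SLE}_{\HH;y,y'}[\xi\subset\ol{B(2,\sqrt\ep)}]$, which tends to $1$ by scaling.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-pairs} for $\kappa\le4$]
The integral~\eqref{eqn-coulomb} now diverges, but we have $h>0$. For any pairing $\pi$, planar or not, let $\Pi(\pi)=\prod_{\{a,b\}\in\pi}|a-b|^{-2h}$, and let $\Pi_*=\max_\pi\Pi(\pi)$. Since $H_D$ increases with $D$, formula~\eqref{eqn-cascade} gives the bound $\cZ_\alpha\le\Pi(\alpha)$ of~\cite{PW}. If $\pi$ contains $\{y,a\}$ and $\{y',b\}$, we can \emph{rewire} it to a pairing $\pi'$ containing $\{y,y'\}$ and $\{a,b\}$. Then
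\begin{equation}\label{eqn-rewire}
\frac{\Pi(\pi)}{\Pi(\pi')}=\Big(\frac{|y-y'|\,|a-b|}{|y-a|\,|y'-b|}\Big)^{2h}.
\end{equation}

\medskip\noindent\textit{Step 1: $\sum_\alpha\cZ_\alpha\ge c^N\Pi_*$.} We use induction on $N$. Let $y,y'$ be two marked points at minimal Euclidean distance, and normalize them to be $\mp1/2$. The $j$th of the other points $x$ on either side has absolute value at least $j+1/2$. The right side of~\eqref{eqn-rewire} is at most $3^{2h}$, so $\Pi_*(x,y,y')\le3^{2h}\Pi_*(x)$. With a fixed positive probability, an $\SLE_\kappa$ curve $\xi$ from $y$ to $y'$ stays in the unit half-disk. In this case the map $z\mapsto z+1/z$ shows that
\[
\frac{H_{\HH\setminus\xi}(a,b)}{H_\HH(a,b)}\ge\frac{(1-a^{-2})(1-b^{-2})}{(1-(ab)^{-1})^2}\ge e^{-C(a^{-2}+b^{-2})}
\]
for any two of the other points. The product of these ratios over any pairing of $x$ is bounded below, since $\sum_j(j+1/2)^{-2}<\infty$. Put $\{y,y'\}$ first in~\eqref{eqn-cascade} and apply the induction hypothesis in $\HH\setminus\xi$. This gives $\sum_\alpha\cZ_\alpha(x,y,y')\ge c'c^{N-1}\Pi_*(x,y,y')$, with $c'$ depending only on $\kappa$. Take $c=c'$.

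\medskip\noindent\textit{Step 2: conclusion.} For an isolated pair, the cross-ratio in~\eqref{eqn-rewire} is $O(1/R)$ by~\eqref{eqn-channel}. Suppose that at least $k/2$ of the pairs are not links of $\alpha$. A rewiring links at most two of the pairs and unlinks none, so we can rewire at least $k/4$ times. Thus $\cZ_\alpha\le(C/R)^{hk/2}\Pi_*$. There are at most $4^N$ planar pairings. By Step~1 and~\eqref{eqn-change-beta}, these $\alpha$ have total probability at most $C^N(C/R)^{hk/2}$.

Now condition on a pairing $\alpha$ which contains at least $k/2$ of the pairs. Given all other chords, the chord of such a pair is an $\SLE_\kappa$ in a subdomain of $D$ with $[y,y']$ on its boundary. By Lemma~\ref{lem-soup}(ii) and~\eqref{eqn-channel}, it meets $\chi$ with conditional probability $o(1)$ as $L\to\infty$. These bounds multiply over the pairs.
\end{proof}

\subsection{Proof of the crossing estimate}
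\label{sec-rsw}

We first note a consequence of Proposition~\ref{prop-rsw}(i). Let $T=(0,5\ell)\times(0,1)$ be a rectangle in a polygon, with no marked points in its closure. Apply Lemma~\ref{lem-markov}(c) with $V=T$ and $U=(\ell,4\ell)\times(0,1)$. The new polygon extends the frame $U$ whose zone is the middle fifth of $T$. Different crossings of $T$ contain different chords meeting this zone. So if the proposition holds for the length $\ell$, then
\begin{equation}\label{eqn-one-crossing}
\PP^\beta_{D,x}[\,T\text{ is crossed at most once}\mid\text{exterior of }(U,V)\,]\ge q(\ell).
\end{equation}
The number of crossings has the parity of the number of marked points on either side of $T$.

\begin{proof}[Proof of Proposition~\ref{prop-rsw}]
\textit{Step 1: long collars.} We prove (ii), together with (i) for $\ell=L_0$ and $q=1/2$. The \emph{collar} is the annulus in case (ii), and the union of the ends, shortened to length $L_0$, in case (i). In case (ii) we take $Z$ to be the whole inside of the annulus. Let $t\in(0,L_0)$ be the coordinate along the collar, increasing towards $Z$, and let $Z_s=Z\cup\{t>s\}$. Let $N_s$ be the number of chords which meet $\ol{Z_s}$.

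Follow each chord from both ends until it hits $\ol{Z_s}$. By Lemma~\ref{lem-markov}(a,b), we are left with a polygon containing $Z_s$ which has $2N_s$ marked points. They form at most two \emph{groups} of consecutive points, one for each component of the collar. Call $N=N_s$ \emph{minimal} if it is $0$, or if it is $1$ in the odd case. We claim that for a large constant $A$, if $N$ is not minimal, then given the exploration,
\begin{equation}\label{eqn-descent}
\PP\Big[N_{s+\delta}>\tfrac{31}{32}N\Big]\le4^{-N},\qquad\text{where }\delta=\begin{cases}A/N,&N\ge6,\\ A,&N\le5.\end{cases}
\end{equation}
Apply~\eqref{eqn-descent} repeatedly. Except on an event of probability at most $\sum_{N\ge1}4^{-N}=1/3$, the number of chords decreases geometrically until it is minimal. The total depth used is at most $32A/6+5A$. So we can take $L_0=11A$.

Suppose that $N\ge6$. Choose at least $N/4$ disjoint \emph{blocks} of four consecutive marked points, each within a group. From the first and last point of every block, follow the chord until it hits $\ol{Z_{s+\delta}}$ or ends. Let $D'$ be the remaining polygon containing $Z_{s+\delta}$. Call a block \emph{open} if both of its explored curves reached $\ol{Z_{s+\delta}}$ and its two middle points are marked points of $D'$. The middle pair of an open block is isolated in $D'$ by the arc of $\bdy Z_{s+\delta}$ between the two tips, and the channels are disjoint.

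The layer $\{s<t<s+\delta\}$ has area at most $2\delta$. Hence fewer than $N/16$ channels meet it in area greater than $32\delta/N$. Every path in a channel from the middle pair to the crosscut has length at least $\delta$ in the layer. So each of the other channels has extremal length at least $\delta N/32=A/32$.

If $N_{s+\delta}>31N/32$, then fewer than $N/16$ blocks contain an end of a chord which misses $\ol{Z_{s+\delta}}$. All other blocks are open, and their middle pairs escape. So at least $N/8$ pairs isolated at distance $A/32$ escape. By Lemma~\ref{lem-pairs} and a union bound over sets of blocks, this has probability at most $(2C\ep(A/32)^{1/8})^N$. This proves~\eqref{eqn-descent} for large $A$.

Suppose that $N\le5$. As $N$ is not minimal, some group contains two consecutive points. Follow the chords from all other points until they hit $\ol{Z_{s+\delta}}$. Either we already see that $N_{s+\delta}<N$, or the two points are isolated at distance $A$ by an arc of $\bdy Z_{s+\delta}$. In the second case $N_{s+\delta}<N$ unless they escape, and Lemma~\ref{lem-pairs} applies. The only exception is $N=1$ in case (ii), where there is no crosscut. There the chord is an $\SLE_\kappa$ and $Z_{s+\delta}$ has small hyperbolic diameter when $A$ is large. So it is hit with small probability, by the one-point estimate of~\cite{Bef}.

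\medskip\noindent\textit{Step 2: short ends.} Let $p(\ell_1,\ell_2)$ be the infimum of the probability in (i) over all frames with ends of lengths at least $\ell_1$ and $\ell_2$, and all extensions. A missing end has length $\infty$. Shorten the first end so that it is $(0,\ell_1)\times(0,1)$. Let $r=\min(\ell_1,1)/4$, $B=B(\ell_1/2,r)$ and $B'=B(\ell_1/2,e^{-5\pi L_0}r)$. Then $B\setminus\ol{B'}$ is a rectangle of length $5L_0$. By Step~1, \eqref{eqn-one-crossing} and parity, with probability at least $1/2$ it is not crossed.

Apply Lemma~\ref{lem-markov}(c) with $V=D\setminus\ol{B'}$ and $U=D\setminus\ol B$. When there is no crossing, the exploration reveals only whole loops in $\ol B$. The new polygon then has the same chords, and it extends a frame with the same zone. Its first end has length at least $\psi(\ell_1)$, the length of $((0,\ell_1)\times(0,1))\setminus\ol{B'}$. Therefore
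\[
p(\ell_1,\ell_2)\ge\tfrac12\,p(\psi(\ell_1),\ell_2),
\]
and similarly for the second end. The function $\psi$ is continuous and $\psi(\ell)>\ell$, so its iterates tend to infinity. After finitely many steps both lengths exceed $L_0$, and Step~1 applies.
\end{proof}

\subsection{Proof of the mixing estimate}
\label{sec-ratio}

\begin{proof}[Proof of Theorem~\ref{thm-mixing}]
Let $F$ be an event determined by $\Gamma|_{\ol Z}$. All constants depend only on $\kappa$ and $\ell$. We use the following remark several times. If an event $G$ has conditional probability at least $c$ given the exterior of a window inside an end, then
\begin{equation}\label{eqn-insert}
\PP[F\cap G]\asymp\PP[F],
\end{equation}
because $F$ is determined by that exterior.

\medskip\noindent\textit{Step 1: no marked points.} We show that $\PP_O[F]\asymp\PP_S[F]$ if $O$ extends the frame $S$. We can treat the ends one at a time, so assume that there is only one. Let $T$ be its inner half and $T'$ its outer half.

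Suppose that $\kappa\le4$, and let $G$ be the event that no loop crosses $T$. By~\eqref{eqn-one-crossing} and parity, \eqref{eqn-insert} holds in both $O$ and $S$. Construct the outermost loops from a Brownian loop soup in $O$ and from its restriction to $S$, and fill equal loops with equal nested ensembles. If $G$ holds in $O$, then no cluster crosses $T$, so the two soups have the same clusters meeting $\ol Z$. Hence $\PP_O[F\cap G]\le\PP_S[F]$. These clusters are also the same if $G$ holds in $S$ and no Brownian loop which leaves $S$ crosses $T'$. The latter event is independent of the soup in $S$ and has probability at least $c$, by Lemma~\ref{lem-soup}(iii). Hence $\PP_O[F]\ge c\,\PP_S[F\cap G]$.

Suppose that $\kappa>4$. Let $G$ be the event that some loop in the closed middle fifth $T_0$ of $T$ touches both horizontal sides. Condition on the exterior of the window used in~\eqref{eqn-one-crossing}. With probability at least $c$, no chord meets $T_0$. Given the chords, we then have a $\CLE_\kappa$ in a domain containing $T_0$. View $T_0$ as a frame whose zone is its middle third, and run the branch of Lemma~\ref{lem-branch} along the bottom side, starting from its midpoint. By Lemmas~\ref{lem-branch} and~\ref{lem-domain}, with probability at least $c$ it hits the top and returns to the bottom before leaving the middle third. The loop containing this excursion realizes $G$. So~\eqref{eqn-insert} holds in both $O$ and $S$.

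Now run the branch $\eta$ along the whole bottom side of the end, from the inner corner towards the outer corner, and stop it when it reaches $\ol{T'}$. Let $G^*$ be the event that it has by then disconnected $\ol Z$ from its target. We have $G\subset G^*$, since $\eta$ traces the outer arc of the loop given by $G$, and all loops traced earlier lie on the inner side of that loop. So $\PP[F\cap G^*]\asymp\PP[F]$ in both domains. On $G^*$, the conditional probability of $F$ given the stopped curve is the same in $O$ and $S$, by Lemma~\ref{lem-branch}. The two laws of the stopped curve are comparable by Lemma~\ref{lem-domain}. This completes Step~1.

\medskip\noindent\textit{Step 2: reduction to at most one chord.} Let $(D,x)$ extend $S$, and let $S'$ be the frame obtained by removing the outer half of each end. Let $G$ be the event that the number of chords meeting $\ol{S'}$ is minimal. Choose a rectangle of length at least $\ell/4$ in the middle of each outer half. Then $G$ occurs if each of these is crossed at most once. Applying~\eqref{eqn-one-crossing} to each end gives $\PP^\beta_{D,x}[G]\ge c$ and $\PP^\beta_{D,x}[F\cap G]\asymp\PP^\beta_{D,x}[F]$.

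Follow all chords from both ends until they hit $\ol{S'}$. This determines $G$. In the even case, on $G$ we are left with an extension of $S'$ without marked points. By Step~1, $\PP^\beta_{D,x}[F]\asymp\PP_{S'}[F]$, which proves the theorem in the even case. In the odd case we are left with an extension $(O,x,y)$ of $S'$ with one marked point at each end.

\medskip\noindent\textit{Step 3: one chord.} Let $R$ be the end of $S'$ at which $y$ lies. Let $O'$ be $O$ with everything beyond $R$ removed, and let $y'$ be the midpoint of the outer side of $R$. It is enough to compare $(O,x,y)$ with $(O',x,y')$. By reversibility we can then do the same at the other end, and arrive at a polygon which depends only on $S$.

Cut $R$ into thirds by vertical segments $\lambda_1$ and $\lambda_2$, with $\lambda_1$ nearer to $Z$. Let $\tau_1$ and $\tau_2$ be their hitting times by the chord $\eta$ from $x$. By Lemma~\ref{lem-domain}, the two laws of $\eta|_{[0,\tau_2]}$ are comparable. Let $G$ be the event that $\eta([\tau_1,\tau_2])$ misses $\ol Z$. It occurs if the inner third of $R$ is crossed only once, so~\eqref{eqn-insert} holds in both polygons. It remains to compare the conditional probabilities of $F$ given $\eta|_{[0,\tau_2]}$, on the event $G$.

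The components already swallowed by $\eta$ carry independent $\CLE_\kappa$'s in both cases. The tip divides $\lambda_2$ into two crosscuts of the unexplored domain. They cut off disjoint domains $S^+$ and $S^-$, which are the same for $O$ and $O'$. On $G$, the set $Z\cap S^\pm$ lies behind a single crosscut of $S^\pm$ contained in $\lambda_1$. Indeed, at time $\tau_1$ it lies behind one of the two parts of $\lambda_1$, in pockets cut off by the inner side of $R$. The curve then avoids these pockets, and those that it does not swallow remain joined to each other along the boundary, away from $\lambda_1$.

Thus $S^\pm$ is a frame with one end, of length at least $\ell/6$, whose zone contains $Z\cap S^\pm$. Apply the even case to $S^-$. Then use Lemma~\ref{lem-markov}(c) to explore from the zone of $S^-$ up to the middle of its end, and apply the even case to $S^+$. The joint law of the configurations in the two zones is therefore comparable to a product law which depends only on the two frames. This gives the required comparison.
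\end{proof}

\section{The Gibbs property determines CLE on a surface with boundary}
\label{sec-bordered}

In this section $\bdy\Sigma\ne\emptyset$, and we fix $\sigma\in H_1(\Sigma;\Zt)$. In Section~\ref{sec-bands} we cut $\Sigma$ into disks and prove uniqueness. In Section~\ref{sec-assemble} we build a measure from a given system of cuts, and in Section~\ref{sec-surgery} we show that it is Gibbs.

\begin{prop}\label{prop-bordered}
There is exactly one Gibbs probability measure of class $\sigma$ on $\Sigma$.
\end{prop}

\subsection{Bands and uniqueness}
\label{sec-bands}

A \emph{band} $B$ is an embedded closed rectangle in $\Sigma$ which meets $\bdy\Sigma$ exactly in its horizontal sides. Its \emph{core} $C_B$ is the middle vertical segment, and $W_B$ is its closed middle third. We view $B$ as a frame with zone $W_B$. For a configuration $\Gamma$, let $E_B$ consist of the arcs of $\Gamma|_{W_B}$ which meet the core, together with the loops that these arcs separate from both vertical sides of $W_B$.

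Let $\cB$ be a finite non-empty family of disjoint bands. Its \emph{faces} are the components of $\Sigma^\circ\setminus\bigcup_BC_B$. Call $\cB$ \emph{filling} if every face is the interior of a closed disk in $\Sigma$, and \emph{redundant} if it remains filling when any one or two bands are deleted. To get a redundant family, cut $\Sigma$ into simply connected pieces along at least one arc, and replace each arc by four parallel bands.

If $\cB$ is filling, then each face $V$ gives a window, with $U=V\setminus\bigcup_BW_B$. The data $e=(E_B)_{B\in\cB}$ determine the polygons of all these windows and a pairing of their marked points. Let $\KK_\cB(e)$ be the law of the configuration obtained by filling the polygons according to~\eqref{eqn-joint}. We need three facts.

\begin{enumerate}[(B1)]
\item Under a Gibbs measure, the conditional law given $(E_B)_{B\in\cB}$ is $\KK_\cB$. This follows from Lemma~\ref{lem-doeblin}.
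\item If $\cB'\subset\cB$ are both filling, then under $\KK_{\cB'}(e')$ the conditional law given $(E_B)_{B\in\cB\setminus\cB'}$ is $\KK_\cB$. Indeed, Lemma~\ref{lem-markov}(c) gives the conditional law of each face of $\cB$ given the others, and Lemma~\ref{lem-doeblin} applies again.
\item Let $\rho_B$ be the law of $E_B$ in a fixed extension of $B$ whose parity is the intersection number $\sigma\cdot C_B$. Let $\cB'$ be filling and disjoint from $B$. Suppose that for each $B'\in\cB'$, the number of arcs of $e'_{B'}$ which cross $W_{B'}$ has the parity $\sigma\cdot C_{B'}$. Then the law of $E_B$ under $\KK_{\cB'}(e')$ is comparable to $\rho_B$, with a constant depending only on $B$.
\end{enumerate}

To see (B3), condition on all faces of $\cB'$ except the one containing $B$. The polygon in this face extends $B$. The cores bordering the part of the face on one side of $C_B$, including $C_B$ itself, add up to zero in $H_1(\Sigma,\bdy\Sigma;\Zt)$. So the parity of the extension is $\sigma\cdot C_B$, and Theorem~\ref{thm-mixing} applies.

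\begin{proof}[Proof of uniqueness in Proposition~\ref{prop-bordered}]
Fix a redundant family $\cB$. By (B1), under a Gibbs measure of class $\sigma$ the law of $E_B$ given the other variables is its law under $\KK_{\cB\setminus\{B\}}$. By (B3) and Lemma~\ref{lem-doeblin}, this determines the law of $(E_B)_{B\in\cB}$. By (B1) it determines the measure.
\end{proof}

\subsection{Assembling the conditional laws}
\label{sec-assemble}

\begin{lem}\label{lem-assemble}
For each redundant family $\cB$ there is a unique probability measure $\PP_\cB$ of class $\sigma$ such that, for each $B\in\cB$, the conditional law given $(E_{B'})_{B'\ne B}$ is $\KK_{\cB\setminus\{B\}}$. Adding bands to $\cB$ does not change $\PP_\cB$.
\end{lem}
\begin{proof}
Uniqueness is proved as above. Number the bands $1,\dots,m$ and let $\rho=\bigotimes_j\rho_j$. Let $g_j(e)$ be the density of $E_j$ at $e_j$, with respect to $\rho_j$, under $\KK_{\cB\setminus\{j\}}((e_i)_{i\ne j})$. Let $g_{jk}(e)=g_{kj}(e)$ be the density of $(E_j,E_k)$ under $\KK_{\cB\setminus\{j,k\}}((e_i)_{i\neq j,k})$. By (B2) and (B3), these densities exist and are bounded away from $0$ and $\infty$, and
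\begin{equation}\label{eqn-compatible}
g_{jk}/g_j\text{ does not depend on }e_j .
\end{equation}
Such statements are meant $\rho$-almost everywhere.

Fix a $\rho$-typical point $e^0$. For a set $I$ of indices, let $e^I$ agree with $e$ on $I$ and with $e^0$ elsewhere. Define
\[
g(e)=\prod_{j=1}^m\frac{g_j(e^{\{1,\dots,j\}})}{g_j(e^{\{1,\dots,j-1\}})} .
\]
By~\eqref{eqn-compatible}, the product of the factors of two consecutive indices $j,k$ is $g_{jk}(e^{I\cup\{j,k\}})/g_{jk}(e^I)$, where $I$ is the set of earlier indices. This is symmetric in $j$ and $k$, so $g$ does not depend on the order of the bands. Putting $j$ last shows that $g/g_j$ does not depend on $e_j$.

Let $\PP_\cB$ be the normalization of $\int g(e)\KK_\cB(e)\,\rho(de)$. Given the other coordinates, $e_j$ has density $g_j$. By (B2), the conditional law of the configuration is then $\KK_{\cB\setminus\{j\}}$, and in particular $E_j=e_j$ almost surely. The configuration has the same intersection number as $\sigma$ with every core. The cores generate $H_1(\Sigma,\bdy\Sigma;\Zt)$, so its class is $\sigma$ by Lefschetz duality.

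By~\eqref{eqn-compatible}, $g/g_{jk}$ depends on neither $e_j$ nor $e_k$. So the conditional law given all but two of the variables is $\KK_{\cB\setminus\{j,k\}}$. If $\cB\setminus\{k\}$ is still redundant, then $\PP_\cB$ has the property which characterizes $\PP_{\cB\setminus\{k\}}$. This proves the last statement.
\end{proof}

\subsection{Independence of the cuts}
\label{sec-surgery}

\begin{proof}[Proof of existence in Proposition~\ref{prop-bordered}]
An \emph{arc system} is a finite non-empty family $\cA$ of disjoint smooth arcs, with ends on $\bdy\Sigma$, which cut $\Sigma$ into simply connected pieces. Let $\PP_\cA=\PP_\cB$, where $\cB$ consists of four thin bands next to each arc and disjoint from the arcs. Any two such families are disjoint from a third one lying closer to the arcs. So by Lemma~\ref{lem-assemble}, $\PP_\cA$ is well defined, and $\PP_\cA=\PP_{\cA'}$ if $\cA\subset\cA'$. In particular, we may replace arcs by nearby parallel arcs.

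We show that $\PP_\cA=\PP_{\cA'}$ for any two systems, by the surgery of~\cite{Hat}. We can assume that they are transverse and have distinct endpoints. If they are disjoint, then both are contained in their union, and we are done. Otherwise, follow an arc of $\cA'$ from $\bdy\Sigma$ to its first intersection with an arc $a\in\cA$. Add to $\cA$ two arcs $a_1,a_2$ which run next to this initial piece and then next to the two halves of $a$. The arcs $a,a_1,a_2$ cut off a disk which lies on only one side of $a$. So we can delete $a$ and still have an arc system. These two moves do not change $\PP_\cA$, and they lower the number of intersections with $\cA'$ by one. The claim follows by induction.

Let $\PP_\Sigma^\sigma$ be the common measure, and let $(U,V)$ be a window. There is an arc system disjoint from $\ol V$. Indeed, take a smooth disk $\Delta\neq\Sigma$ which is a neighborhood of $\ol V$ in $\Sigma$. If $\Delta\subset\Sigma^\circ$, move any arc system off $\Delta$. Otherwise, take the arcs of the frontier of $\Delta$ and add arcs which cut up the rest of $\Sigma$. Choose the bands disjoint from $\ol V$. Then $V$ lies in the polygon of one face, and Lemma~\ref{lem-markov}(c) shows that $\PP_\Sigma^\sigma$ is Gibbs for $(U,V)$.
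\end{proof}

The measure $\PP_\Sigma^\sigma$ is the limit of the resampling chain of Lemma~\ref{lem-doeblin}. It therefore depends measurably on $\Sigma$ whenever the bands can be chosen measurably, as they can for the random surfaces below.

\section{The Gibbs property determines CLE on a closed surface}
\label{sec-closed}

We show in Section~\ref{sec-holes} that the Gibbs property survives the removal of a loop, and we compare the laws of this loop on different surfaces. Theorem~\ref{thm-main} is proved in Section~\ref{sec-three}, and Theorem~\ref{thm-identify} in Section~\ref{sec-identify}.

\subsection{Holes}
\label{sec-holes}

In this subsection $\Sigma$ may have a boundary. Let $J\subset W$ be Jordan domains with closures in a coordinate disk in $\Sigma^\circ$. The \emph{filling} of a loop in $W$ is the union of the loop and its bounded complementary components. Consider the loops in $W$ whose filling is a closed Jordan domain with $\ol J$ in its interior. Under a Gibbs measure there are finitely many, and their fillings are nested because loops do not cross. If there is one, the \emph{hole} $E$ is the innermost such loop together with all the loops in its filling. For a hole $e$, let $\Sigma_e$ be the surface with boundary obtained by removing the interior of the filling.

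\begin{lem}\label{lem-inherit}
Under a Gibbs probability measure on $\Sigma$, for almost every $e$ the conditional law of the other loops given $E=e$ is a Gibbs measure on $\Sigma_e$.
\end{lem}
\begin{proof}
Let $\gamma$ be the outer loop of the hole and $K$ its filling. Fix a window $(U,V)$ of $\Sigma$, with polygon $D$, and a point $z\in U$. We work on the event that $\gamma\not\subset\ol V$ and $z\notin K$. Then $\gamma$ is a union of revealed arcs and chords of $D$. Let $D'$ be the component of $D\setminus\gamma$ containing $z$.

Condition on the exterior, and fix a set of marked points. The chords from these points determine whether they are exactly the chords of a single loop. Whether this loop is the outer loop of the hole is then determined by the loops in its filling, which lie outside $D'$. Apply Lemma~\ref{lem-markov}(a) and sum over the sets of marked points. We find that, given $E$ and everything else outside $D'$, the content of $D'$ has the law~\eqref{eqn-mcle} with the induced pairing. For almost every $e$, this holds given $E=e$ simultaneously for a countable dense family of windows and points.

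Now let $(U',V')$ be any window of $\Sigma_e$. As $K$ is a closed Jordan domain, $\ol{V'}$ is a closed disk in $\Sigma$. It does not contain all of $\bdy K$, since $V'\ne\Sigma_e^\circ$. So our countable family contains a window for which $\ol U$ is a neighborhood of $\ol{V'}$ and $\gamma\not\subset\ol V$, and a point $z\in V'$. Then $V'\subset D'$. Lemma~\ref{lem-markov}(c), applied in $D'$, gives the Gibbs property for $(U',V')$.
\end{proof}

Let $Q_r=(-r,r)^2$. Fix $A$ so large that Proposition~\ref{prop-rsw}(ii) applies to $Q_4\subset Q_A$. We also require that, with positive probability, the outermost loop winding around $0$ of a $\CLE_\kappa$ in $Q_{2A}$ has a complementary component containing $Q_4$. Next fix $r$ so small that a $\CLE_\kappa$ in $Q_3$ has a hole for $(J,W)=(Q_r,Q_1)$ with positive probability. This is possible by Lemma~\ref{lem-jordan}. A \emph{site} is a conformal embedding of $\ol{Q_{2A}}$ in $\Sigma^\circ$. It comes with the window $(Q_A,Q_{2A})$ and the hole for $(Q_r,Q_1)$.

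\begin{lem}\label{lem-hole-law}
There are a non-zero finite measure $\rho$ on holes and a constant $c>0$ with the following properties.
\begin{enumerate}[(i)]
\item If $Q_A\subset D\subset Q_{2A}$, then the law of $E$ under any $\PP^\beta_{D,x}$ is at least $c\rho$.
\item Let $\bdy\Sigma\ne\emptyset$, and let $\pi$ be a simple path from the center of a site to $\bdy\Sigma$. Let $j\in\Zt$ be the intersection number of $\pi$ with the loops outside the hole. Under $\PP_\Sigma^\sigma$, restricted to the event that the hole exists, the law of $(E,j)$ is equivalent to the product of $\rho$ and counting measure.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a $\CLE_\kappa$ in a simply connected domain $O\supset Q_3$. Here $j$ does not depend on $\pi$: it is the parity of the number of loops outside the hole which wind around $0$. Let $\rho_O^j$ be the law of $E$ restricted to the event that the hole exists and has this parity. Put $\rho^j=\rho^j_{Q_3}$ and $\rho=\rho^0+\rho^1$. We claim that
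\begin{equation}\label{eqn-hole-compare}
\rho_O^j\asymp\rho^j\qquad\text{uniformly over }Q_4\subset O\subset Q_{2A}.
\end{equation}
Let $O_1$ be the part of $O$ between the vertical crosscuts through $(\pm3,0)$. The vertical crosscuts through $(\pm2,0)$ make it a frame, with ends of length at least $1/\operatorname{area}(Q_{2A})$. In turn, $O_1$ extends the frame $Q_3$ with zone $(-3,3)\times(-2,2)$. In both frames we can take $\pi$ inside the zone, so that $(E,j)$ is determined by the configuration there. Two applications of Theorem~\ref{thm-mixing} give~\eqref{eqn-hole-compare}. The same argument works for any disk $O$ containing the site, with constants depending on $O$, if we prolong the four vertical segments to disjoint crosscuts.

Now take $O=Q_{2A}$, and condition on the outermost loop winding around $0$. With positive probability it has a complementary component $O'\supset Q_4$. The loops in $O'$ form a $\CLE_\kappa$ with the same hole and the opposite parity. By~\eqref{eqn-hole-compare}, $\rho^{j+1}\ge c\rho^j$ for both $j$. Hence $\rho^0\asymp\rho^1\asymp\rho$.

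For (i), Proposition~\ref{prop-rsw}(ii) shows that the chords miss $\ol{Q_4}$ with probability at least $1/2$. Apply~\eqref{eqn-hole-compare} to the complementary component containing $Q_4$. For (ii), choose a window $(U,V)$ in which $U$ is a frame with one end, whose zone contains the site and $\pi$. Given the exterior, the polygon is an even extension of this frame. By Theorem~\ref{thm-mixing}, the law of $(E,j)$ is comparable to its law under $\PP_U$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
\label{sec-three}

By Proposition~\ref{prop-bordered}, we can assume that $\bdy\Sigma=\emptyset$. Fix $\sigma$. For a site $i$, let $E_i$ be its hole and let $\cH_i$ be the event that the hole exists. Removing one disk from a closed surface does not change $H_1$, so $\PP^\sigma_{\Sigma_e}$ makes sense. Define a finite measure $m_i$ on $\cH_i$ by choosing $e$ according to $\rho$ and adding a sample from $\PP^\sigma_{\Sigma_e}$.

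\begin{proof}[Proof of uniqueness]
By Lemmas~\ref{lem-inherit} and~\ref{lem-hole-law}(i) and Proposition~\ref{prop-bordered}, every Gibbs probability measure of class $\sigma$ is at least $c\,m_1$. So no two of them are mutually singular. Suppose that $\mu\ne\mu'$ are two such measures. For each window they have the same conditional law given the exterior, so $d\mu/d(\mu+\mu')$ is a function of the exterior. The positive and negative parts of $\mu-\mu'$ are therefore Gibbs. They are non-zero and mutually singular, which is a contradiction.
\end{proof}

For existence, we first find the right density for the hole.

\begin{lem}\label{lem-three}
Let $1,2,3$ be disjoint sites. There are positive functions $\lambda_i$ such that the measures $\mu_i=\lambda_i(E_i)\,m_i$ are finite and $\mu_i=\mu_k$ on $\cH_i\cap\cH_k$ for all $i,k$. Up to a scalar, $\mu_1$ is determined by the sites $1$ and $2$.
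\end{lem}
\begin{proof}
Join the centers by paths $\pi_{12},\pi_{23},\pi_{31}$ which bound a triangle, each avoiding the third site. On $\cH_i\cap\cH_k$, let $j_{ik}\in\Zt$ be the intersection number of $\pi_{ik}$ with the loops outside the two holes. When all three holes exist, $j_{12}+j_{23}+j_{31}=0$.

Restrict $m_i$ to $\cH_i\cap\cH_k$. By Lemma~\ref{lem-hole-law}(ii), the law of $(E_i,E_k,j_{ik})$ is equivalent to the product of $\rho\otimes\rho$ and counting measure. Given these variables, the other loops are Gibbs on the surface with two holes, by Lemma~\ref{lem-inherit}. Their class there is determined by $\sigma$ and $j_{ik}$. By Proposition~\ref{prop-bordered}, this conditional law is the same under $m_i$ and $m_k$. Hence
\[
\frac{dm_i}{dm_k}=r_{ik}(E_i,E_k,j_{ik})\in(0,\infty)\qquad\text{on }\cH_i\cap\cH_k .
\]
Thus $r_{12}r_{23}r_{31}=1$ on $\cH_1\cap\cH_2\cap\cH_3$. By Lemma~\ref{lem-hole-law}(ii) for the surface with two holes, this identity holds for $\rho^{\otimes3}$-almost every $(e_1,e_2,e_3)$ and for all four triples $(j_{12},j_{23},j_{31})$ with sum zero.

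Let $t_{ik}=r_{ik}(\cdot,\cdot,1)/r_{ik}(\cdot,\cdot,0)$. Comparing the four triples gives $t_{12}t_{23}=t_{23}t_{31}=t_{31}t_{12}=1$. The $t_{ik}$ are positive, so they all equal $1$. Thus $r_{ik}$ depends only on $(e_i,e_k)$.

Fix a typical $e_3^0$, and put $\lambda_1(e_1)=r_{31}(e_3^0,e_1)$ and $\lambda_2(e_2)=1/r_{23}(e_2,e_3^0)$. Then $r_{12}=\lambda_2/\lambda_1$, and so $\lambda_2r_{23}=\lambda_1/r_{31}$. The left side does not depend on $e_1$, and the right side does not depend on $e_2$. So both equal a function $\lambda_3(e_3)$. Now $r_{ik}=\lambda_k/\lambda_i$ for all $i,k$, which means that $\mu_i=\mu_k$ on $\cH_i\cap\cH_k$. The relation $r_{12}=\lambda_2/\lambda_1$ determines $\lambda_1$ up to a scalar.

Finally, choose a set $X$ of holes with $\rho(X)>0$ on which $\lambda_1$ is bounded. Given $E_2$, the measure $\mu_2$ is Gibbs for the window of site $1$. By Lemma~\ref{lem-hole-law}(i),
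\[
c\,\rho(X)\,|\mu_2|\le\mu_2[E_1\in X]\le\mu_1[E_1\in X]=\int_X\lambda_1\,d\rho<\infty .
\]
So $\mu_2$ is finite, and the others are finite by symmetry.
\end{proof}

\begin{proof}[Proof of existence]
Each $\mu_i$ is Gibbs for every window whose closure misses site $i$. By Lemma~\ref{lem-hole-law}(i), the event $\cH_i$ has conditional probability bounded below given the exterior of window $i$. So
\begin{equation}\label{eqn-determined}
\text{a finite measure which is Gibbs for window $i$ is determined by its restriction to $\cH_i$.}
\end{equation}

\medskip\noindent\textit{Step 1: removing the condition that holes exist.} Let $\nu$ be the common restriction of $\mu_1$ and $\mu_2$ to $\cH_1\cap\cH_2$. Let $\omega$ be the data exterior to both windows $1$ and $2$, and let $\PP_\omega$ be as in~\eqref{eqn-joint}. Under $\nu$, the content of each of the two polygons, given everything else, has the law~\eqref{eqn-mcle} conditioned to contain a hole. By Lemma~\ref{lem-doeblin}, the conditional law of $\nu$ given $\omega$ is $\PP_\omega[\,\cdot\mid\cH_1\cap\cH_2]$. Define
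\[
\mu=\int\frac{\PP_\omega}{\PP_\omega[\cH_1\cap\cH_2]}\,\nu(d\omega).
\]
This is a finite non-zero measure of class $\sigma$. It is Gibbs for windows $1$ and $2$, and it equals $\nu$ on $\cH_1\cap\cH_2$. The measures $\mu|_{\cH_1}$ and $\mu_1$ are both Gibbs for window $2$ and agree on $\cH_2$. So $\mu|_{\cH_1}=\mu_1$ by~\eqref{eqn-determined}, and likewise $\mu|_{\cH_2}=\mu_2$.

By~\eqref{eqn-determined}, the pairs of sites $(1,3)$ and $(2,3)$ lead to the same measure $\mu$. By the last statement of Lemma~\ref{lem-three}, we can also replace one of the three sites by any site $0$ which is disjoint from the other two. For such a site, $\mu$ is Gibbs for window $0$, and $\mu|_{\cH_0}$ is a measure $\mu_0=\lambda_0(E_0)\,m_0$.

\medskip\noindent\textit{Step 2: an arbitrary window.} Given a window $(U,V)$, choose a site $0$ in $\Sigma\setminus\ol V$ so small that it meets at most one of the sites $1,2,3$. Let $\omega$ now be the data exterior to both $(U,V)$ and window $0$. The measure $\mu_0$ is Gibbs for $(U,V)$, and it is the restriction to $\cH_0$ of a measure which is Gibbs for window $0$. By Lemma~\ref{lem-doeblin}, its conditional law given $\omega$ is $\PP_\omega[\,\cdot\mid\cH_0]$. The measure $\int\PP_\omega[\cH_0]^{-1}\,\PP_\omega\,\mu_0(d\omega)$ is Gibbs for both windows and agrees with $\mu$ on $\cH_0$. By~\eqref{eqn-determined} it equals $\mu$. So $\mu$ is Gibbs, and $\PP_\Sigma^\sigma$ is its normalization.
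\end{proof}

The remaining assertions of Theorem~\ref{thm-main} follow from the remarks after Definition~\ref{def-gibbs}.

\subsection{The disk, the sphere and the annulus}
\label{sec-identify}

\begin{proof}[Proof of Theorem~\ref{thm-identify}]
Nested $\CLE_\kappa$ on the disk is Gibbs by Lemma~\ref{lem-markov}(c), so it is the unique Gibbs measure.

On the sphere, use a window around $\infty$. Almost surely $\infty$ lies on no chord, so it is surrounded by arbitrarily small loops, whose fillings are Jordan domains by Lemma~\ref{lem-jordan}. Let $W_k=\{|z|>k\}\cup\{\infty\}$. Choose $J_k\ni\infty$ so small that the hole for $(J_k,W_k)$ exists with probability tending to $1$. By Lemma~\ref{lem-inherit} and the case of the disk, the loops outside the hole form a $\CLE_\kappa$ in a Jordan domain containing $\{|z|<k\}$. These ensembles converge to whole-plane $\CLE_\kappa$ by~\cite[Theorem~A.1]{MWW}.

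For the last statement, fix a countable dense family of pairs $(J,W)$ in the disk. A loop which misses the unit circle is the outer loop of the hole for some pair in the family. The first such pair is determined by the loop and the loops in its filling. The outer loop of a hole is $\gamma$ if and only if it winds around $0$ and exactly $M$ loops outside the hole are non-contractible in the annulus. The second condition forces the class $M\bmod2$. So the statement follows from Lemma~\ref{lem-inherit} and Proposition~\ref{prop-bordered}.
\end{proof}

\appendix

\section{Standard facts about SLE and CLE}
\label{sec-appendix}

We record here the known results used in Sections~\ref{sec-mixing} and~\ref{sec-closed}, in the form in which we need them.

\begin{lem}\label{lem-soup}
Let $\kappa\in(8/3,4]$.
\begin{enumerate}[(i)]
\item The outermost loops of a $\CLE_\kappa$ are the outer boundaries of the outermost clusters of a Brownian loop soup, whose intensity depends only on $\kappa$.
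\item Let $D'\subset D$ be simply connected domains which share a boundary arc $[y,y']$. The $\SLE_\kappa$ curves from $y$ to $y'$ in the two domains can be coupled so that the region between the curve and the arc is smaller in $D'$.
\item In a simply connected domain, the Brownian loop measure of the loops which cross a rectangle of length at least $\ell$ is at most $C(\ell)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is due to Sheffield and Werner~\cite{SW}. Werner and Wu~\cite{WW} construct $\SLE_\kappa$ as the boundary of a Poisson cloud of Brownian excursions from the arc to itself, together with the loop soup clusters that it meets. Both ingredients increase with the domain, which gives (ii). For (iii), map the domain to $\HH$ so that one vertical side is unbounded and the other has diameter $1$. The two sides are connected sets at extremal distance at least $\ell$, so their Euclidean distance is at least $c(\ell)$. The loops in $\HH$ which meet a given unit half-disk and have diameter at least $c(\ell)$ have finite mass.
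\end{proof}

\begin{lem}\label{lem-branch}
Let $\kappa\in(4,8)$, and let $I$ be a boundary arc of a domain carrying a $\CLE_\kappa$. The \emph{branch} along $I$ concatenates the outer arcs, from the first to the last point of contact with $I$, of those loops touching $I$ whose interval of contact is maximal. It is an $\SLE_\kappa(\kappa-6)$ between the ends of $I$. Given the branch up to a stopping time, the law of the configuration in the components cut off from the target depends only on the stopped curve and on those components. In a rectangle, the branch along the bottom side from its midpoint has positive probability to hit the top and return to the bottom before leaving the middle third.
\end{lem}
\begin{proof}
The first two statements are part of the construction of $\CLE_\kappa$ in~\cite{She}; see also~\cite[Lemma~A.2]{GMQ}. The last follows from two applications of~\cite[Lemma~2.5]{MWu}.
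\end{proof}

\begin{lem}\label{lem-domain}
Let $O$ extend a frame $S$. Consider an $\SLE_\kappa$, or for $\kappa>4$ an $\SLE_\kappa(\kappa-6)$, started from a point of $\bdy Z\cap\bdy S$ and stopped when it hits an inner side. Its laws in $O$ and in $S$, with targets on or beyond the same outer side, are comparable. If $S$ has one end, the constant depends only on $\kappa$ and on a lower bound for its length. If $S$ is a rectangle whose zone is its middle third, the constant depends only on $\kappa$ and $S$.
\end{lem}
\begin{proof}
Map $O$ to $\HH$ so that the curve goes from $0$ to $\infty$ and $Z$ has diameter $1$. Then $Z$ is at distance at least $\zeta>0$ from the outer sides, where $\zeta$ has the stated dependence. This follows as in Lemma~\ref{lem-soup}(iii) in the first case, and from reflection and Koebe's theorem in the second. By~\cite[Lemmas~2.7 and~2.8]{MWu}, the two laws, stopped on leaving a fixed bounded set at distance at least $\zeta/2$ from where the domains and targets differ, have densities bounded in terms of that set, $\zeta$ and $\kappa$. We can take the set to be one of finitely many unions of squares of side $\zeta/10$.
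\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman. On the number of incipient spanning clusters. \emph{Nuclear Phys. B} 485, 1997.

\bibitem{AMY} V.~Ambrosio, J.~Miller and Y.~Yuan. Multiple $\SLE_\kappa$ from $\CLE_\kappa$. arXiv:2503.08958.

\bibitem{ACSW} M.~Ang, G.~Cai, X.~Sun and B.~Wu. SLE loop measure and Liouville quantum gravity. arXiv:2409.16547.

\bibitem{AHSY} M.~Ang, N.~Holden, X.~Sun and P.~Yu. Conformal welding of quantum disks and multiple SLE: the non-simple case. arXiv:2310.20583.

\bibitem{ARS} M.~Ang, G.~Remy and X.~Sun. The moduli of annuli in random conformal geometry. arXiv:2203.12398.

\bibitem{Bef} V.~Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36, 2008.

\bibitem{Bes} J.~Besag. Spatial interaction and the statistical analysis of lattice systems. \emph{J. Roy. Statist. Soc. Ser. B} 36, 1974.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.

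\bibitem{FLPW} Y.~Feng, M.~Liu, E.~Peltola and H.~Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

\bibitem{GMQ} E.~Gwynne, J.~Miller and W.~Qian. Conformal invariance of $\CLE_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. arXiv:1811.00514.

\bibitem{Hat} A.~Hatcher. On triangulations of surfaces. \emph{Topology Appl.} 40, 1991.

\bibitem{KW} A.~Kemppainen and W.~Werner. The nested simple conformal loop ensembles in the Riemann sphere. \emph{Probab. Theory Related Fields} 165, 2016.

\bibitem{KL} M.~Kozdron and G.~Lawler. The configurational measure on mutually avoiding SLE paths. \emph{Fields Inst. Commun.} 50, 2007.

\bibitem{IG} J.~Miller and S.~Sheffield. Imaginary geometry I, III and IV. \emph{Probab. Theory Related Fields} 164, 2016; \emph{Ann. of Math.} 184, 2016; \emph{Probab. Theory Related Fields} 169, 2017.

\bibitem{MWW} J.~Miller, S.~Watson and D.~Wilson. The conformal loop ensemble nesting field. \emph{Probab. Theory Related Fields} 163, 2015.

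\bibitem{MWe} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362, 2018.

\bibitem{MWu} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.

\bibitem{PW} E.~Peltola and H.~Wu. Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF. \emph{Comm. Math. Phys.} 366, 2019.

\bibitem{Sch} O.~Schramm. Scaling limits of loop-erased random walks and uniform spanning trees. \emph{Israel J. Math.} 118, 2000.

\bibitem{She} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.

\bibitem{SWW} S.~Sheffield, S.~Watson and H.~Wu. Simple CLE in doubly connected domains. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53, 2017.

\bibitem{SW} S.~Sheffield and W.~Werner. Conformal loop ensembles: the Markovian characterization and the loop-soup construction. \emph{Ann. of Math.} 176, 2012.

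\bibitem{WW} W.~Werner and H.~Wu. From CLE($\kappa$) to SLE($\kappa,\rho$)'s. \emph{Electron. J. Probab.} 18, 2013.

\bibitem{Wu} H.~Wu. Hypergeometric SLE: conformal Markov characterization and applications. \emph{Comm. Math. Phys.} 374, 2020.

\bibitem{Zhan} D.~Zhan. Existence and uniqueness of nonsimple multiple SLE. \emph{J. Stat. Phys.} 191, 2024.

\end{thebibliography}

\section{The filling of a loop}

The following fact is used in Section~\ref{sec-closed} to produce holes.

\begin{lem}\label{lem-jordan}
Almost surely, every loop of a $\CLE_\kappa$ which misses the boundary of the domain has a filling which is a closed Jordan domain.
\end{lem}
\begin{proof}
For $\kappa\le4$ the loops are simple. For $\kappa>4$, Ang, Cai, Sun and Wu~\cite{ACSW} show that the loop intensity measure of whole-plane $\CLE_\kappa$ is a multiple of the $\SLE_\kappa$ loop measure. They also show that its image under taking the outer boundary is a multiple of the $\SLE_{16/\kappa}$ loop measure, which is carried by simple loops. So the statement holds in the whole plane. The loops of a whole-plane $\CLE_\kappa$ in a bounded complementary component of a suitable loop form a $\CLE_\kappa$ there~\cite[Section~2.3]{GMQ}. Conformal invariance then gives the statement in every simply connected domain.
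\end{proof}

\end{document}
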